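\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\mH}{\mathscr H}
\newcommand{\la}{\lambda}
\newcommand{\by}{\mathbf y}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\renewcommand{\Re}{\operatorname{Re}}
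\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The bad Boussinesq equation on the circle]
{Integration of the bad Boussinesq equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37K15, 37K20, 35Q53, 35R25, 47E05}
\keywords{third order periodic operator, bad Boussinesq equation, lifespan, finite-gap solutions}

\begin{abstract}
We solve the Cauchy problem for the ill-posed Boussinesq equation with smooth periodic data of arbitrary size. The self-adjoint third order Lax operator supplies two sequences, which are nonlinear analogs of the growing and the decaying Fourier modes. A solution exists on a given time interval if and only if these sequences satisfy the same condition as in the linear theory. This gives the exact lifespan. A solution is bounded on the whole time axis if and only if it is finite-gap, and every solution bounded for positive times converges to a quasi-periodic one. Finally, every solution on a compact time interval is a limit of global quasi-periodic solutions, and the initial values of such solutions are dense.
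\end{abstract}

\maketitle

\section{Introduction and main results}

We study the Cauchy problem for the \emph{bad Boussinesq equation}
\begin{equation}\label{B}
\dot p=\partial q,\qquad \dot q=\tfrac13\partial(\partial^2p+4p^2),\qquad x\in\T=\R/\Z,
\end{equation}
where $\dot p=p_t$ and $\partial p=p'=p_x$. The initial value $u=(p,q)$ is any pair of real $C^\infty$ functions. A \emph{solution} on an interval $I$ is a real pair of class $C^\infty(\T\times I)$. The means of $p,q$ are conserved and need not vanish. Thus \eqref{B} covers Boussinesq's water wave equation $v_{tt}=v_{xx}+(v^2)_{xx}+v_{xxxx}$ with any period $L$ and constant mass: put $v=4L^{-2}p(x/L,\sqrt3\,t/L^2)-\frac12$. Equation \eqref{B} has Zakharov's Lax form \cite{Za}
\begin{equation}\label{Lax}
\dot H=i(HK-KH),\qquad H=i\partial^3+ip\partial+i\partial p+q,\qquad K=-\partial^2-\tfrac43p .
\end{equation}

The problem is ill-posed. Put $\wh f_n=\int_0^1fe^{-2\pi inx}dx$ and
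\[
w^\pm=q\mp\frac{p'}{\sqrt3},\qquad \nu_n=\frac{(2\pi n)^2}{\sqrt3}.
\]
The linearization at zero gives $\wh w^\pm_n(t)=\wh w^\pm_n(0)e^{\pm\nu_nt}$. It is solvable on $[0,t]$ exactly when $\wh w^+_n(0)e^{\nu_nt}$ is \emph{rapidly decreasing}, that is, $O(|n|^{-m})$ for every $m$. The energy of \eqref{B} is indefinite and gives no a priori bound.

On the line, inverse scattering for $H$ goes back to Deift--Tomei--Trubowitz \cite{DTT}. Charlier--Lenells \cite{CL1,CL2} solved the Cauchy problem for Schwartz data under certain spectral assumptions, and expressed the existence time through the decay of a reflection coefficient; see also Charlier \cite{C}. On the circle, McKean \cite{McK} treated the good Boussinesq equation, which is well-posed and has a non-self-adjoint Lax operator, for small data. For recent results on that equation, again for small data, see Badanin--Korotyaev \cite{BK3} and Chen--Shan \cite{CS}.

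For \eqref{B} itself, special families of solutions are known. These are the theta function solutions (Krichever \cite{Kr}, Dubrovin--Natanzon \cite{DN}), the small solutions on a center manifold (de la Llave \cite{L}) and the small KAM tori (de la Llave--Sire \cite{LS}). To our knowledge, no criterion of solvability was known, even for small data. With the integration of \eqref{B} in view, Badanin--Korotyaev \cite{BK1,BK2} developed the direct spectral theory of $H$. The present paper carries out this integration.

We recall the objects studied in \cite{BK1}. Let $M(\la)$ be the monodromy matrix of the equation $Hy=\la y$. Its eigenvalues $\tau_1,\tau_2,\tau_3$ are the \emph{multipliers}. The zeros of the entire function $\rho=\prod_{j<l}(\tau_j-\tau_l)^2$ are the \emph{ramifications}. Put
\[
\omega=e^{2\pi i/3},\qquad a_n=\pi n\Big(1+\frac i{\sqrt3}\Big),\qquad
\cD_n=\{\la=z^3:|z-a_n|\le1\},\qquad n\in\Z .
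\]
For large $|n|$ there are two ramifications $r_n^\pm$ in $\cD_n$. Let $r_n=\frac12(r_n^++r_n^-)$.

We add one more piece of spectral data; the details are in Lemma \ref{handle}. Over $\cD_n$ one multiplier stays far from the other two. These two are the values of one holomorphic function $\tau$ on the curve
\begin{equation}\label{conic}
\eta^2=(\la-r_n^+)(\la-r_n^-),\qquad\la\in\cD_n .
\end{equation}
The sign of $\eta$ is chosen so that, for $|z-a_n|=1$, the multiplier close to $e^{iz}$ lies on the sheet where $\eta$ is close to $\la-r_n$. At exactly one point $(\mu_n,\eta_n)$ of this curve there is a solution $y\ne0$ with $y(x+1)=\tau y(x)$ and $y(0)=0$. We define
\begin{equation}\label{zeta}
\zeta_n^\pm=\tfrac12(\mu_n-r_n\mp\eta_n).
\end{equation}
Our first result shows that these numbers are nonlinear Fourier coefficients.

\begin{theorem}\label{T1}
i) For each $s\ge1$, as $|n|\to\infty$,
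\begin{gather}
\zeta_n^\pm=\frac{\wh w^\pm_{\pm n}}{\omega^{\pm1}-1}+O(|n|^{-s-1}),\qquad
16\,\zeta_n^+\zeta_n^-=(r_n^+-r_n^-)^2,\label{as}\\
|\zeta_{-n}^\pm|=|\zeta_n^\pm|\big(1+O(|n|^{-1})\big),\label{sym}
\end{gather}
uniformly for $u$ in bounded subsets of $H^{s+1}(\T)\times H^s(\T)$.

ii) Let $u(t)$, $t\in I$, be a solution which is bounded in $C^\infty(\T)$. Then the multipliers do not depend on $t$, and for all large $|n|$
\begin{equation}\label{ev}
\dot\zeta_n^\pm=\pm\big(\nu_n+O(1)\big)\zeta_n^\pm\qquad\text{uniformly in $n$ and $t\in I$}.
\end{equation}
\end{theorem}

The main result is the following criterion.

\begin{theorem}\label{T2}
Let $u\in C^\infty(\T,\R^2)$ and $t_1,t_2\ge0$. Equation \eqref{B} has a solution on $[-t_1,t_2]$ with initial value $u$ if and only if the sequences
\begin{equation}\label{crit}
\zeta_n^+(u)e^{\nu_nt_2},\qquad\zeta_n^-(u)e^{\nu_nt_1}
\end{equation}
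are rapidly decreasing as $n\to+\infty$. The solution is unique. In particular, its maximal interval of existence has the endpoints $-t_-$ and $t_+$, where
\begin{equation}\label{life}
t_\pm=\liminf_{n\to+\infty}\frac1{\nu_n}\log\frac1{|\zeta_n^\pm(u)|}\in[0,\infty].
\end{equation}
\end{theorem}

\noindent{\bf Remark.}
i) There is no smallness or genericity assumption. Only the tails of the sequences enter \eqref{crit}, so no finite part of the spectral data can produce a singularity. The solution is found from one linear Fredholm equation, see \eqref{chi}--\eqref{pq}.

ii) The ordinary Fourier coefficients cannot replace $\zeta_n^\pm$ in \eqref{life}. For a cnoidal wave, which is a global solution, they decay only exponentially.

iii) By \eqref{as}, a solution on an interval of length $t$ satisfies $r_n^+-r_n^-=O(e^{-\nu_nt/2})$.

\medskip

We call $u$ \emph{finite-gap} if $\zeta_n^+=\zeta_n^-=0$ for all large $n$. A solution is \emph{quasi-periodic} if it has the form $\mathbf u(x,t\boldsymbol\alpha)$ with $\mathbf u\in C^\infty(\T\times\T^d)$ and $\boldsymbol\alpha\in\R^d$ for some $d\ge0$.

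\begin{theorem}\label{T3}
For $u\in C^\infty(\T,\R^2)$ the following statements are equivalent.

a) The solution exists on $[0,\infty)$ and $p$ is bounded on $\T\times[0,\infty)$.

b) $\zeta_n^+(u)=0$ for all large $n$.

c) The solution exists on $[0,\infty)$, and there is a quasi-periodic solution $u_\infty$ such that $\|u(t)-u_\infty(t)\|_{C^m(\T)}=O(t^{-1})$ as $t\to+\infty$, for every $m$.

\noindent The same holds for $(-\infty,0]$ and $\zeta_n^-$. In particular, the solution is global and bounded if and only if $u$ is finite-gap.
\end{theorem}

The last theorem says that all solutions are limits of finite-gap ones.

\begin{theorem}\label{T4}
i) Every solution on a compact interval $I$ is the limit in $C^\infty(\T\times I)$ of global quasi-periodic finite-gap solutions. The initial values of such solutions are dense in $C^\infty(\T,\R^2)$.

ii) For any prescribed values $t_\pm\in[0,\infty]$ of \eqref{life}, the corresponding initial values are dense in $C^\infty(\T,\R^2)$. So are the initial values of global unbounded solutions.
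\end{theorem}

\noindent{\bf Remark.}
i) Finite-gap potentials of the Hill operator are dense by Marchenko--Ostrovskii \cite{MO}. For the good Boussinesq equation, density in a small ball is in \cite{BK3}.

ii) The implication a)$\Rightarrow$b) is akin to the theorem of Pinkall--Sterling \cite{PS} that doubly periodic solutions of the elliptic sinh-Gordon equation have finite type. For simply periodic solutions of that equation see Klein \cite{Kl}.

\medskip

Let us indicate the origin of the tools. The numbers \eqref{zeta} are a complex version of the gap coordinates of Korotyaev \cite{K}, see also \cite{BK3}. The points $(\mu_n,\eta_n)$ correspond to McKean's divisor \cite{McK}, and \eqref{ev} is a form of the Dubrovin equations. We encode $u$ by a subspace of $L^2$ on a contour, as Segal--Wilson \cite{SW} do, and derive the Lax equations by Krichever's uniqueness argument \cite{Kr}. The idea that a reflection symmetry yields a vanishing lemma is known from inverse scattering (Zhou \cite{Zh}) and from the reality theory of \cite{DN}.

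Our contour consists of one large circle and infinitely many small ones. The large circle encloses the part of the spectral curve about which nothing is known, and this part enters the proof of solvability only through one inequality, which expresses the self-adjointness of $H$. The inequality is preserved by the flow and survives passage to the limit. The first fact excludes singularities, and the second controls the solution as $t\to\infty$.

The paper is organized as follows. Section 2 contains the facts about the monodromy matrix. Theorems \ref{T1}, \ref{T2}, \ref{T3} and \ref{T4} are proved in Sections 3, 4, 5 and 6, respectively. The proof of a reduction lemma is given in the Appendix.

\section{Monodromy matrix}

We write $\nabla=-i\partial$, $\la=z^3$, $z_j=\omega^{j-1}z$ and $f^\#(z)=\overline{f(\bar z)}$. For real $s\ge1$ let $\cH^s$ be the real space $H^{s+1}(\T)\times H^s(\T)$ with norm $\|\cdot\|_s$, and let $\cH^s_\C$ be its complexification. In Sections 2 and 3 the estimates, and the meaning of the word ``large'', are uniform on bounded sets of coefficients.

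For $\by=(y,\nabla y,\nabla^2y-py)^\top$ the equation $Hy=\la y$ becomes
\begin{equation}\label{sys}
\nabla\by=A\by,\qquad A=\begin{pmatrix}0&1&0\\p&0&1\\ \la-q&p&0\end{pmatrix}.
\end{equation}
We define $M$ by $\by(1)=M(\la)\by(0)$; it differs from the matrix of \cite{BK1} by a constant conjugation. It is entire and $\det M=1$. Let $\cU$ be the matrix with the columns $(1,z_j,z_j^2)^\top$. Then
\begin{equation}\label{Q}
\cU^{-1}A\,\cU=Z+Q,\qquad Z=\diag(z_j),\qquad Q_{jl}=\frac{(z_j+z_l)p-q}{3z_j^2}.
\end{equation}
The resonances are located by the identities
\begin{equation}\label{res}
z_1-z_2-2\pi n=(1-\omega)(z-a_n),\qquad(1+\omega)a_n=\frac{2\pi in}{\sqrt3},\qquad(1-\omega^2)a_n^2=i\nu_n .
\end{equation}
Since $\bar a_n=\omega a_{-n}$, the set
\[
U=\{z:|z-\omega^ja_n|\ge\tfrac12\ \text{for all } j,n\in\Z\}
\]
is invariant under $z\mapsto\omega z$ and $z\mapsto\bar z$. We consider two cases:
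\[
\text{(A)}\quad z\in U,\qquad\qquad\text{(B)}\quad|z-a_n|\le\tfrac32,\quad n\ne0 .
\]
Let $\cR$ be the following projection on periodic matrix functions. In case (A) it keeps only the means of the diagonal entries. In case (B) it also keeps the harmonic $e^{2\pi inx}$ of the entry $(1,2)$ and the harmonic $e^{-2\pi inx}$ of the entry $(2,1)$. Put
\[
\|f\|_{s,z}^2=\sum_m(1+|m|)^{2s}\min(1+|m|,|z|)^2|\wh f_m|^2 .
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{red}
Let $u\in\cH^s_\C$, let $z$ satisfy (A) or (B), $|z|\ge1$, and let $\varepsilon=\|u\|_s/|z|$ be smaller than a constant depending on $s$. There are periodic matrices $V$ and $E=\cR E$, analytic in $(z,u)$, such that the substitution $\by=\cU(1+V)\mathbf v$ turns \eqref{sys} into $\nabla\mathbf v=(Z+E)\mathbf v$, and
\[
\|V\|_{s,z}=O(\varepsilon),\qquad\|E-\cR Q\|_{s,z}=O(\varepsilon^2).
\]
In case (A) the change $z\mapsto\omega z$ permutes the indices of $V$ and $E$ cyclically.
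\end{lemma}

In case (A) the matrix $E$ is constant and diagonal. Hence for large $z\in U$ there is a Floquet solution $\psi(x,z)$ with $\psi(0,z)=1$ and multiplier $\tau(z)=e^{ik(z)}$, analytic in $z$, such that
\begin{equation}\label{psi}
k(z)=z+O(z^{-1}),\qquad e^{-ik(z)x}\psi(x,z)=1+O(z^{-1})\quad\text{in }H^s(\T).
\end{equation}
The multipliers at $\la$ are $\tau(z_j)$, and they are distinct by \eqref{res}. Let $\bpsi(z)$ be the vector $\by(0)$ for $y=\psi(\cdot,z)$. Then
\begin{equation}\label{Psi}
\Psi:=\big(\bpsi(z_1),\bpsi(z_2),\bpsi(z_3)\big)=\cU\big(1+O(z^{-1})\big).
\end{equation}
Let $J$ be the $3\times3$ matrix with ones on the antidiagonal and zeros elsewhere.

\begin{lemma}\label{mon}
Let $u\in\cH^1$ be real. In i) and ii) let $z\in U$ be large.

i) If $u$ is smooth, then $K\psi/\psi=z^2+O(z^{-1})$.

ii) We have $k^\#=k$. The spectral projection of $M(z^3)$ for $\tau(z)$ is
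\begin{equation}\label{proj}
\Pi=h\,\bpsi\,(\bpsi^\#)^\top J,\qquad\text{where}\quad h=h^\#=\frac{1+O(z^{-1})}{3z^2}.
\end{equation}

iii) Let $|\epsilon|=1$. The matrix $M(\la)-\epsilon$ is invertible for $\la\notin\R$. The poles of $\mathcal M=i(M+\epsilon)(M-\epsilon)^{-1}J$ are simple, and the residues are nonnegative matrices.
\end{lemma}

\begin{proof}
i) By \eqref{psi}, $v=\nabla\psi/\psi=z+O(z^{-1})$ in $C^2(\T)$. The Riccati equation
$v^3+3v\nabla v+\nabla^2v-2pv-\nabla p+q=z^3$ then gives $v=z+\frac{2p}{3z}+O(z^{-2})$. It remains to use $K\psi/\psi=v^2+\nabla v-\frac43p$.

ii) The matrix $JA$ is symmetric. Hence solutions $y,\wt y$ with the parameters $\la,\mu$ satisfy
\begin{equation}\label{Lag}
\partial(\wt\by^*J\by)=i(\la-\bar\mu)\,y\,\overline{\wt y}.
\end{equation}
In particular, $M(\bar\la)^*JM(\la)=J$. Thus $1/\tau^\#(z)$ is a multiplier at $z^3$, and by \eqref{psi} it is $\tau(z)$. The same identity gives $\bpsi^\#(z_j)^\top J\bpsi(z_l)=0$ for $j\ne l$. This proves \eqref{proj} with $1/h=(\bpsi^\#)^\top J\bpsi$. The asymptotics of $h$ follows from \eqref{Psi}.

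iii) Let $y$ be the solution with initial vector $\by_0$. By \eqref{Lag},
\[
\by_0^*(M^*JM-J)\by_0=-2\Im\la\int_0^1|y|^2dx .
\]
So $M\by_0=\epsilon\by_0$ with $\by_0\ne0$ forces $\la\in\R$. For $\by_0=(M-\epsilon)^{-1}J\mathbf f$ the left side equals $\Im(\mathbf f^*\mathcal M\mathbf f)$. Hence $\Im\la\cdot\Im(\mathbf f^*\mathcal M\mathbf f)\le0$ for each $\mathbf f\in\C^3$. A meromorphic function with this property has only simple poles, with positive residues. Polarization completes the proof.
\end{proof}

\section{Ramifications and the divisor}

We now justify definition \eqref{zeta} and find the exact form of $\Psi$ near $r_n$. For $|\la-r_n|\ge1$ we let $\eta$ denote the branch of \eqref{conic} close to $\la-r_n$, and we put
\[
\xi=\tfrac12(\la-r_n+\eta),\qquad m_\pm=\frac{\eta_n\pm\eta}{\la-\mu_n}.
\]

\begin{lemma}\label{handle}
Let $u\in\cH^s_\C$ and let $|n|$ be large. The numbers $r_n,\mu_n,\eta_n$ are well defined and analytic in $u$. They satisfy \eqref{as} and $r_n=a_n^3+O(n)$. For $\frac12\le|z-a_n|\le1$ we have $\Psi=S_n\Phi_n$, where $S_n$ is invertible and analytic in $u$ and in $\la\in\cD_n$, and
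\begin{equation}\label{Phi}
\Phi_n=\frac12\begin{pmatrix}1+m_+&1+m_-\\1-m_+&1-m_-\end{pmatrix}\oplus1
=\begin{pmatrix}\dfrac{\xi}{\xi-\zeta_n^-}&\dfrac{-\zeta_n^+}{\xi-\zeta_n^+}\\[3mm]
\dfrac{-\zeta_n^-}{\xi-\zeta_n^-}&\dfrac{\xi}{\xi-\zeta_n^+}\end{pmatrix}\oplus1 .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{red} in case (B). After the substitution $\mathbf v=\diag(e^{2\pi inx},1,1)\wt{\mathbf v}$ the system has a constant matrix $B$. Thus $M=Se^{iB}S^{-1}$ with $S=\cU(1+V(0))$. We multiply the columns of $S$ by factors $1+O(n^{-1})$, and conjugate $B$ accordingly, so that the first row of $S$ becomes $(1,1,1)$. By \eqref{Q} and \eqref{res},
\begin{equation}\label{block}
\begin{gathered}
B=\begin{pmatrix}\beta+\alpha_0&b_0\\c_0&\beta-\alpha_0\end{pmatrix}\oplus k_3,\qquad
2\alpha_0=(1-\omega)(z-a_n)+O(n^{-1}),\\
b_0=-\frac{\wh w_n^+}{3a_n^2}+O(|n|^{-s-3}),\qquad
c_0=-\frac{\wh w_{-n}^-}{3\omega^2a_n^2}+O(|n|^{-s-3}).
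\end{gathered}
\end{equation}
Here $|\Im(k_3-\beta)|$ is large and $|2\alpha_0|<3$. Hence $B$ and $e^{iB}$ have the same eigenvectors, and $\rho$ differs from $\alpha_0^2+b_0c_0$ by a nonvanishing factor. By Rouch\'e's theorem there are two zeros, both with $z=a_n+O(n^{-1})$. By the maximum principle,
\[
\alpha_0^2+b_0c_0=F^2(\la-r_n^+)(\la-r_n^-),\qquad F=\frac{1-\omega}{6a_n^2}\big(1+O(n^{-1})\big),
\]
with $F$ holomorphic. The function $\tau$ on \eqref{conic} is $e^{i(\beta+F\eta)}$. Put $(\alpha,b,c)=(\alpha_0,b_0,c_0)/F$. Then $\alpha^2+bc=\eta^2$ and
\[
b=\frac{2\wh w_n^+}{\omega-1}+O(|n|^{-s-1}),\qquad c=-\frac{2\wh w_{-n}^-}{\omega^{-1}-1}+O(|n|^{-s-1}).
\]
By Cauchy's estimate, the $\la$-derivatives in $\cD_n$ satisfy $\alpha_\la=1+O(n^{-1})$ and $b_\la,c_\la=O(|n|^{-s-2})$.

A Floquet solution attached to a point of \eqref{conic} vanishes at $0$ exactly when it corresponds to the eigenvector $(1,-1,0)^\top$ of $B$. This means $2\alpha-b+c=0$ and $\eta=\alpha-b$. The first equation has one simple root $\mu_n$ in $\cD_n$, and the second determines $\eta_n$. At $\la=\mu_n$ we get
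\[
\eta_n=-\tfrac12(b+c),\qquad\mu_n-r_n=\tfrac12(\alpha^2+bc)_\la=\tfrac12(b-c)+O(|n|^{-s-1}).
\]
This gives the first relation in \eqref{as}, and the second follows from \eqref{conic}. The numbers $r_n,\mu_n$ are given by contour integrals, so they and $\eta_n$ are analytic in $u$.

The eigenvectors of $B$ with coordinate sum $1$ are $(0,0,1)^\top$ and $(\phi_\pm,1-\phi_\pm,0)^\top$, where
\[
\phi_\pm=\frac{\alpha-b\pm\eta}{2\alpha-b+c}=f_1+f_2m_\pm .
\]
Here $f_1,f_2$ are holomorphic in $\cD_n$ and $f_2$ has no zeros. This proves $\Psi=S_n\Phi_n$ with the first form of $\Phi_n$. The second form follows from $\la-r_n-\eta=2\zeta_n^+\zeta_n^-/\xi$ and $\la-\mu_n=(\xi-\zeta_n^+)(\xi-\zeta_n^-)/\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
i) It remains to prove \eqref{sym}. By \eqref{proj},
\begin{equation}\label{compl}
\sum_{z^3=\la}h(z)\bpsi(z)\bpsi^\#(z)^\top=J .
\end{equation}
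Conjugation maps $\{r_n^\pm\}$ onto $\{r_{-n}^\pm\}$, and it interchanges the first two sheets because $\bar a_n=\omega a_{-n}$. Let $\wt\Phi$ be the matrix $\overline{\Phi_{-n}(\bar\la)}$ with the first two columns interchanged. By \eqref{compl} and Lemma \ref{handle}, $\Phi_n\diag(h(z_j))\wt\Phi^\top$ extends holomorphically to $\cD_n$. On $\partial\cD_n$ its entry $(1,1)$ equals
\[
-\frac{\overline{\zeta_{-n}^+}\,(1+O(n^{-1}))+\omega\zeta_n^+(1+O(n^{-1}))}{3a_n^2(\la-r_n)} .
\]
The integral of this entry over $\partial\cD_n$ vanishes, which gives \eqref{sym} for $\zeta^+$. The entry $(2,2)$ gives it for $\zeta^-$.

ii) Let $H(t)y=\la y$ for all $t$. By \eqref{Lax}, $\dot y+iKy$ solves the same equation. So it vanishes if and only if its Cauchy data at $x=0$ vanish, that is, $\dot\by(0,t)=\mathcal B(t,\la)\by(0,t)$ with a certain matrix $\mathcal B$ polynomial in $\la$. Hence the joint solutions of
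\begin{equation}\label{joint}
Hy=\la y,\qquad i\dot y=Ky
\end{equation}
form a three-dimensional space. It is invariant under $x\mapsto x+1$, and therefore the multipliers are conserved. We may assume that $0\in I$. For large $z\in U$ the joint solution equal to $\psi(x,z)$ at $t=0$ remains a Floquet solution. By Lemma \ref{mon} i), it is
\begin{equation}\label{psit}
\psi(x,t,z)=e^{\int_0^t\varkappa\,dt}\,\psi(x,z;u(t)),\qquad\varkappa(t,z)=-iz^2+O(z^{-1}).
\end{equation}

Thus $\bpsi=\bpsi(z;u(t))$ satisfies $\dot\bpsi+\varkappa\bpsi=\mathcal B\bpsi$. So $\partial_t+\varkappa$ preserves the class of functions $g\bpsi$, where the row $g$ is smooth in $t$ and holomorphic in $\la\in\cD_n$. By \eqref{Phi}, on the first two sheets this is the class of functions $g_1+g_2m$, where $m=m_\pm$ and $g_1,g_2$ are holomorphic. Applying the operator to $1$ we get $\varkappa=g_1+g_2m$. Applying it to $m$ we see that the class contains
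\[
\dot m+g_2m^2=\frac{\dot\eta_n+g_2\,(\la+\mu_n-2r_n)}{\la-\mu_n}+\frac{\dot\mu_n+2g_2\eta_n}{\la-\mu_n}\,m .
\]
Since $m_+\ne m_-$, the coefficients of $1$ and $m$ are unique. Hence both numerators vanish at $\la=\mu_n$, which means $\dot\zeta_n^\pm=\pm2g_2(\mu_n)\zeta_n^\pm$. On $\partial\cD_n$ we have
\[
2g_2=\big(\varkappa(z_1)-\varkappa(z_2)\big)\frac{\la-\mu_n}{\eta}=-i(1-\omega^2)z^2+O(1).
\]
By the maximum principle, the last estimate of $2g_2$ holds throughout $\cD_n$. At $\la=\mu_n$ we have $z=a_n+O(n^{-1})$, and \eqref{res} gives \eqref{ev}.
\end{proof}

\section{The Cauchy problem}

Fix a smooth real $u$ and a large integer $N$. How large $N$ must be depends only on a bound for $\|u\|_1$. Let $c_n=a_n+O(n^{-1})$ be the cube root of $r_n$ near $a_n$. Introduce the contours
\[
\Sigma_0=\{|z|=R\},\quad R=\frac{(2N+1)\pi}{\sqrt3},\qquad
\Sigma_n=\bigcup_{j=0}^2\{|z-\omega^jc_n|=n^{-2}\},\quad|n|>N .
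\]
All circles are oriented counterclockwise, and $\overline{\Sigma_n}=\Sigma_{-n}$ under conjugation. Let $\Sigma$ be their union and $\cE$ their common exterior. Let $\Lambda_n$ be the domain in the $\la$-plane bounded by the image of $\Sigma_n$.

For $n\ne0$ we have $|\la-r_n|\to4\pi^2$ on $\Sigma_n$. Hence $\Phi_n=1+O(n^{-1})$ in $\cD_n\setminus\Lambda_n$. By Lemma \ref{handle}, the functions $\tau,\bpsi,h$ extend holomorphically to the closure of $\cE$, and $\Psi$ is invertible there. From now on, asymptotics in $z$ refer to $z\to\infty$ in $U$.

Let $\mH=L^2(\Sigma)$. Let $\mH_+$ be the orthogonal sum of the Hardy spaces of the discs, and $P_+$ the orthogonal projection onto it. The length of $\Sigma$ is finite, so $1\in\mH_+$. Put
\[
Cf(z)=\frac1{2\pi i}\int_\Sigma\frac{f(z')\,dz'}{z'-z},
\]
and let $C_+f$, $C_-f$ be the boundary values from inside and from outside, so that $C_+-C_-=1$. The distances between the circles are bounded below. Therefore $C_+-P_+:\mH\to\mH_+$ has a bounded kernel and is compact.

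For $f\in\mH$ and $n\ne0$ we have $\|f\|_{L^1(\Sigma_n)}=O(n^{-1})\|f\|_{L^2(\Sigma_n)}$. For large $z\in U$ the sequence
\[
\frac{|z|}{|n|\dist(z,\Sigma_n)}=O\Big(\frac1{|n|}+\frac1{1+\big||z|-|a_n|\big|}\Big)
\]
is bounded in $\ell^2$. Hence $Cf=O(z^{-1})$.

We call a function \emph{exterior} if it is holomorphic in $\cE$ and of Hardy class $H^2$ near each circle, and we identify it with its boundary values. The identity $f=C_+f-C_-f$ and Cauchy's formula give, for $f\in\mH$ and $c\in\C$,
\begin{equation}\label{ext}
C_+f=c\quad\Longleftrightarrow\quad f\ \text{is exterior and}\ f=c+O(z^{-1}).
\end{equation}

For $|\epsilon|=1$, $\epsilon\ne\tau(\pm R)$, define
\[
\mathcal I_n(f)=\frac1{2\pi}\int_{\Sigma_n}\frac{\tau+\epsilon}{\tau-\epsilon}\,ff^\#h\,d\la,\qquad d\la=3z^2dz .
\]
Note that $|\tau(z)|=1$ in the closure of $\cE$ only for real $z$, by Lemma \ref{mon} iii) and \eqref{psi}. A closed subspace $W=\bigoplus W_n$ with $W_n\subset L^2(\Sigma_n)$ is called \emph{positive} if
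\begin{equation}\label{pos}
\mathcal I_0(f)\ge0,\qquad\mathcal I_n(f)=0\quad(n\ne0)
\end{equation}
for all $f\in W$ and all such $\epsilon$. Two properties are immediate. Positivity is preserved when each $W_n$ is multiplied by a continuous function $\gamma$ on $\Sigma$ with $\gamma\gamma^\#=1$. It is also preserved under norm limits of the orthogonal projections $P_W$.

We say that $W$ has \emph{index zero} if $P_+:W\to\mH_+$ is Fredholm of index zero.

\begin{lemma}\label{van}
Let $W$ be positive.

i) If $f$ is exterior, $f=O(z^{-1})$ and $f|_{\Sigma_n}\in W_n$ for all $n$, then $f=0$.

ii) If $W$ has index zero, then $C_+:W\to\mH_+$ is an isomorphism.
\end{lemma}

\begin{proof}
i) Let $\epsilon=e^{i\kappa}$. Each interval $[\,|a_n|+1,|a_{n+1}|-1]$, $n>N$, has length between $1$ and $2$. So it contains a number $r$ with $\dist(\pm r,\kappa+2\pi\Z)\ge\frac14$. On the circles $|z|=r$ the function $\frac{\tau+\epsilon}{\tau-\epsilon}=-i\cot\frac{k-\kappa}2$ is bounded as $r\to\infty$. Apply the residue theorem to the integrand of $\mathcal I_n$ in $\cE\cap\{|z|<r\}$. By \eqref{pos} we obtain
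\[
\mathcal I_0(f)+\sum_{R<|z|<r,\ \tau(z)=\epsilon}\frac{6z^2h(z)}{k'(z)}\,|f(z)|^2=O(r^{-1}).
\]
The points $z$ in the sum are real, and $h,k'>0$ there. All terms on the left are nonnegative, so all of them vanish. Varying $\epsilon$, we find that $f=0$ on a real interval. Hence $f=0$.

ii) The operator is Fredholm of index zero, because $C_+-P_+$ is compact. It is injective by \eqref{ext} and i).
\end{proof}

We attach to $u$ the subspaces
\[
W_n=\{g(z^3)\bpsi(z)|_{\Sigma_n}:\ g\ \text{is a row with entries in the Hardy space }H^2(\Lambda_n)\},
\]
and we put
\[
\theta=xz-tz^2,\qquad\Theta=\diag(\theta(z_j)),\qquad W(x,t)=\bigoplus_ne^{-i\theta}W_n .
\]

\begin{lemma}\label{ind}
Let the sequences \eqref{crit} be rapidly decreasing, and let $I=[-t_1,t_2]$. Then $W(x,t)$ is positive and has index zero for all $(x,t)\in\R\times I$. Moreover, $W(x,t)=\cG\mH_+$, where $\cG=\bigoplus\cG_n$ is an invertible operator on $\mH$ which is norm smooth in $(x,t)$. The norms of $\cG_n-1$ and of all its derivatives are rapidly decreasing in $n$, locally uniformly in $(x,t)$.
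\end{lemma}

\begin{proof}
Let $f=g_n\bpsi$ on $\Sigma_n$. By \eqref{proj},
\[
\mathcal I_n(f)=\frac1{2\pi i}\int_{\partial\Lambda_n}g_n(\la)\mathcal M(\la)g_{-n}(\bar\la)^*d\la .
\]
Lemma \ref{mon} iii) gives \eqref{pos}. Since $\theta^\#=\theta$, the space $W(x,t)$ is positive as well.

For $n\ne0$ identify $f\in L^2(\Sigma_n)$ with the row $(f(z_1),f(z_2),f(z_3))$ on $|z-c_n|=n^{-2}$. Let $\cG_n$ be right multiplication by
\begin{equation}\label{Gn}
G_n=e^{i\Theta}\Phi_ne^{-i\Theta}.
\end{equation}
The matrices $S_n$ and $e^{i\Theta}$ are holomorphic and invertible in $\cD_n$, so $\cG_n$ maps the Hardy space onto $e^{-i\theta}W_n$. By \eqref{res}, on this circle
\[
i\theta(z_1)-i\theta(z_2)=2\pi inx+\nu_nt+O(|x|+|t|).
\]
Hence the off-diagonal entries of $G_n$ are $O(|\zeta_n^\pm|e^{\pm\nu_nt})$, and the first two diagonal entries are $1+O(|\zeta_n^\mp|)$. Each derivative in $x$ or $t$ costs a factor $O(n^2)$. The hypothesis and \eqref{sym} give the rapid decrease.

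On $\Sigma_0$ write $f=g(z^3)(1,z,z^2)^\top$ with a row $g$ of class $L^2$, and put $\cG_0f=e^{-i\theta}g\bpsi$. In terms of $g$, the operator $P_+$ is the Riesz projection and $\cG_0$ is right multiplication by $G_0=\Psi e^{-i\Theta}\cU^{-1}$. This matrix is a single-valued function of $\la$.

Thus $P_+\cG|_{\mH_+}$ is a direct sum of block Toeplitz operators which tend to $1$ in norm. By the Gohberg--Krein theorem \cite{GK}, a block Toeplitz operator with a continuous invertible symbol is Fredholm, and its index is minus the winding number of the determinant. We have
\[
\det G_n=1+O(n^{-1}),\qquad\det G_0=e^{-i\Tr\Theta}\big(1+O(R^{-1})\big).
\]
All the winding numbers vanish, so the index is zero.
\end{proof}

The argument on $\Sigma_0$ is valid for any polynomial $\theta(z)$, since $\Tr\Theta$ is then a polynomial in $\la$. We shall use this in Section 5.

\begin{proof}[Proof of Theorem \ref{T2}]
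Suppose that a solution exists on $I=[-t_1,t_2]$. By \eqref{as}, the sequences $\zeta_n^+(u(t_2))$ and $\zeta_n^-(u(-t_1))$ are rapidly decreasing. By \eqref{ev}, so are the sequences \eqref{crit}.

Conversely, let \eqref{crit} be rapidly decreasing. By Lemmas \ref{van} and \ref{ind}, the equation
\begin{equation}\label{chi}
C_+\cG(x,t)\phi=1,\qquad\phi\in\mH_+,
\end{equation}
has a unique solution for every $(x,t)\in\R\times I$, and it is smooth in $(x,t)$. Put $\chi=\cG\phi\in W(x,t)$. Since $C\phi=0$ in $\cE$, we have $\chi=1-C(\cG-1)\phi$ there. The density $(\cG-1)\phi$ is rapidly decreasing. Hence
\begin{equation}\label{exp}
\chi\sim1+\sum_{m\ge1}\frac{\chi_m(x,t)}{z^m},\qquad
\chi_m=\frac1{2\pi i}\int_\Sigma z^{m-1}(\cG-1)\phi\,dz ,
\end{equation}
and this expansion can be differentiated in $x$ and $t$. Define
\begin{equation}\label{pq}
\wt p=\tfrac32\nabla\chi_1,\qquad\wt q=2\wt p\chi_1-\nabla\wt p-3\nabla\chi_2,
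\end{equation}
and let $\wt H,\wt K$ be the operators \eqref{Lax} with these coefficients. We show that $(\wt p,\wt q)$ is the required solution.

\emph{The equation.} The function $\varphi=e^{i\theta}\chi$ belongs to $W_n$ on each $\Sigma_n$. These spaces do not depend on $(x,t)$ and are invariant under multiplication by $\la$. So they contain $(\wt H-\la)\varphi$ and $i\dot\varphi-\wt K\varphi$. By \eqref{exp} and \eqref{pq}, both functions are $e^{i\theta}O(z^{-1})$. Lemma \ref{van} i) gives
\[
\wt H\varphi=\la\varphi,\qquad i\dot\varphi=\wt K\varphi .
\]
The differential operator $\partial_t\wt H-i[\wt H,\wt K]$ therefore annihilates $\varphi$ for all $z$, and so it is zero. This is \eqref{B}.

\emph{Periodicity.} We have $\tau^{-1}W_n\subset W_n$, because $\tau^{-1}g\bpsi=gM^{-1}\bpsi$. By \eqref{psi},
\[
\tau^{-1}\varphi(x+1,t)-\varphi(x,t)=e^{i\theta}O(z^{-1}).
\]
By Lemma \ref{van} i) this difference vanishes. Hence $\wt p,\wt q$ are $1$-periodic.

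\emph{Reality.} Fix $t$ and put
\[
Y(x,x',\la)=\sum_{z^3=\la}h(z)\,\varphi(x,t,z)\,\varphi^\#(x',t,z).
\]
By \eqref{compl}, on $\partial\Lambda_n$ this function has the form $g(\la)J\wt g(\bar\la)^*$ with rows $g,\wt g$ of Hardy class. So $Y$ and its $x$-derivatives are entire in $\la$. By \eqref{proj}, \eqref{exp} and Liouville's theorem,
\[
Y=\nabla_xY=0,\qquad\nabla_x^2Y=1\qquad\text{at }x=x'.
\]
Thus $Y$ is the Cauchy kernel of $\wt H-\la$, up to a constant factor. Consequently the functions $Y(x,\cdot,\la)$, $x\in\R$, span the solution space of the transposed equation
\[
(-i\partial^3-i\wt p\partial-i\partial\wt p+\wt q)y=\la y .
\]
By the definition of $\varphi^\#$, they also solve this equation with $\wt p,\wt q$ replaced by their conjugates. The two equations must coincide, so $\wt p,\wt q$ are real.

\emph{Initial value and uniqueness.} We have $\psi(x,z)=g(x,\la)\bpsi(z)$, where the entire row $g$ is the first row of the fundamental matrix of \eqref{sys}. By \eqref{psi} and Lemma \ref{van} i), $\varphi(x,0,z)=\psi(x,z)$. Hence $(\wt p,\wt q)=u$ at $t=0$.

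Now take any solution on $I$ with initial value $u$. The joint solution \eqref{psit} of \eqref{joint} again has the form $g(x,t,\la)\bpsi(z)$ with $g$ entire, and it equals $e^{i\theta}(1+O(z^{-1}))$. So it coincides with $\varphi$, and the solution coincides with $(\wt p,\wt q)$.

Formula \eqref{life} follows directly from the criterion.
\end{proof}

\section{Bounded solutions}

\begin{lemma}\label{reg}
If $u(t)$ is a solution on $[0,\infty)$ and $p$ is bounded, then $u(t)$ is bounded in $C^\infty(\T)$.
\end{lemma}

\begin{proof}
For $n\ne0$ we have $\partial_t^2\wh p_n=\nu_n^2\wh p_n-\frac4{\sqrt3}\nu_n\wh{(p^2)}_n$. Since $\wh p_n$ is bounded,
\[
\wh p_n(t)=e^{-\nu_nt}\wh p_n(0)+\frac2{\sqrt3}\int_0^\infty\big(e^{-\nu_n|t-t'|}-e^{-\nu_n(t+t')}\big)\wh{(p^2)}_n(t')\,dt'.
\]
The function $\sup_{n\ne0}|n|e^{-\nu_n|t|}$ is integrable on $\R$. So if $p^2$ is bounded in $H^m(\T)$, then $p$ is bounded in $H^{m+1}(\T)$. Starting from $m=0$, we find that $p$ is bounded in $C^\infty(\T)$. Then so is $\ddot p$, by the equation, and so is $\dot p=\partial q$, by interpolation. The mean of $q$ is constant.
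\end{proof}

Assume now that $\zeta_n^+=0$ for all large $n$. By \eqref{sym} we may assume this for $|n|>N$. Then $r_n^+=r_n^-$ for these $n$, and $\tau(z)$ is holomorphic for $|z|\ge R$. The normalization of the curve $\det(M(\la)-\tau)=0$ is parametrized by $z$ over $|\la|\ge R^3$. Adding the point $z=\infty$, we obtain a compact connected Riemann surface $\Gamma$. It carries the antiholomorphic involution $\sigma(\la,\tau)=(\bar\la,1/\bar\tau)$, which is $z\mapsto\bar z$ near $\infty$.

Let $\cP$ be the space of real polynomials $\vartheta(z)$ of degree at most $d$ with $\vartheta(0)=0$. For $\vartheta\in\cP$ there is a unique Abelian integral $\Omega_\vartheta$ which is holomorphic on $\Gamma\setminus\{\infty\}$, has real periods, and satisfies $\Omega_\vartheta=\vartheta(z)+O(z^{-1})$ near $\infty$. It is linear in $\vartheta$. Let $\cL\subset\cP$ be the closed subgroup of those $\vartheta$ for which all periods lie in $2\pi\Z$.

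\begin{lemma}\label{tor}
We have $\Omega_\vartheta^\#=\Omega_\vartheta$ for $|z|\ge R$. If $d$ is large, then $\cP/\cL$ is a compact torus.
\end{lemma}

\begin{proof}
By uniqueness, $\overline{\sigma^*d\Omega_\vartheta}=d\Omega_\vartheta$. This gives the first statement. It also shows that the class of $d\Omega_\vartheta$ lies in the subspace of $H^1(\Gamma,\R)$ fixed by $\sigma^*$.

Conversely, take a class in this subspace. Like every class, it is represented by a meromorphic differential $\varpi$ whose only pole is at $\infty$. The differential $\frac12(\varpi+\overline{\sigma^*\varpi})$ represents the same class, and it has a real principal part and no residue. So it is some $d\Omega_\vartheta$. Thus for large $d$ the space $\cP$ is mapped onto the fixed subspace. This subspace is spanned by integral classes, since $\sigma^*$ preserves $H^1(\Gamma,\Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
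The implication c)$\Rightarrow$a) is clear. Assume a). By Lemma \ref{reg} and Theorem \ref{T1}, for every large $n$ the function $\zeta_n^+(u(t))$ is bounded and its modulus is at least $|\zeta_n^+(u)|e^{t}$. This gives b).

Assume b). By Theorem \ref{T2} the solution exists on $[0,\infty)$. We prove c) in four steps. Fix $d\ge2$ as in Lemma \ref{tor}.

\emph{Step 1: dependence on the subspace.} Call a closed subspace $W\subset\mH$ \emph{regular} if $C_+:W\to\mH_+$ is an isomorphism. This condition is open with respect to $P_W$. For regular $W$ the solution $\chi\in W$ of $C_+\chi=1$ is $P_WC_+^*(C_+P_WC_+^*)^{-1}1$, where $C_+$ is regarded as a map $\mH\to\mH_+$. Hence
\[
\chi_1(W)=\frac1{2\pi i}\int_\Sigma\chi\,dz
\]
is a smooth function of $P_W$. By \eqref{exp} and \eqref{pq}, $p=\frac32\nabla\chi_1(W(x,t))$.

For $\ell\in\cL$ put $\gamma_\ell=e^{i(\Omega_\ell-\ell)}$. This function is holomorphic for $|z|\ge R$, with $\gamma_\ell=1+O(z^{-1})$ and $\gamma_\ell\gamma_\ell^\#=1$. By \eqref{ext}, passing from $W$ to $\gamma_\ell W$ preserves regularity and multiplies $\chi$ by $\gamma_\ell$. This adds to $\chi_1$ a constant independent of $W$.

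By Lemma \ref{tor} we can choose $\ell_t\in\cL$ so that $\vartheta_t=\ell_t-tz^2$ is bounded. Then the space $\gamma_{\ell_t}W(x,t)$ is positive and
\begin{equation}\label{pg}
p(x,t)=\tfrac32\nabla\chi_1\big(\gamma_{\ell_t}W(x,t)\big).
\end{equation}

\emph{Step 2: a finite-dimensional model.} Let $\Gamma_0\subset\Gamma$ be the part lying over $\Lambda_0$. The projection $\Pi$ is a rational function of $M$ and $\tau$, so it is meromorphic on $\Gamma_0$. So is $\bpsi$, which is the third column of $\Pi$ divided by $\Pi_{13}$. Let $\mathfrak c$ be an effective divisor in $\Gamma_0$ which dominates the poles of $\Pi$ and $\bpsi$. Let $H^2(\pm\mathfrak c)\subset L^2(\Sigma_0)$ consist of the boundary values of the meromorphic functions on $\Gamma_0$ which have divisor $\ge\mp\mathfrak c$ and are of Hardy class near $\Sigma_0$. Then
\[
H^2(-\mathfrak c)\subset W_0\subset H^2(\mathfrak c).
\]
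To see the first inclusion, note that $f=g\bpsi$, where $g(\la)$ is the first row of the sum of $f\Pi$ over the three points above $\la$.

The quotient $\mathcal F=H^2(\mathfrak c)/H^2(-\mathfrak c)$ is the finite-dimensional space of truncated Laurent series at the points of $\mathfrak c$. Let $\Gr$ be the Grassmannian of subspaces of $\mathcal F$ which have the same dimension as $W_0/H^2(-\mathfrak c)$. We identify its points with their preimages in $L^2(\Sigma_0)$.

Fix paths from $\Sigma_0$ to the points of $\mathfrak c$. They determine germs of $\Omega_\vartheta$ at these points. Let $L_\vartheta$ be multiplication by these germs in $\mathcal F$. The operators $L_\vartheta$ commute and are linear in $\vartheta$. For $\ell\in\cL$ the operator $e^{iL_\ell}$ is multiplication by the single-valued function $e^{i\Omega_\ell}$.

Since $\zeta_n^+=0$, the matrix $\Phi_n$ is triangular. Let $W_n^\infty$ be the image of the Hardy space under the diagonal part of $\Phi_n$. For $x\in\R$, $\vartheta\in\cP$ and $X\in\Gr$ put
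\[
\cW(x,\vartheta,X)=e^{-i(xz+\vartheta)}\big(e^{iL_\vartheta}X\big)\oplus\bigoplus_{|n|>N}W_n^\infty .
\]
Every point of $\Gr$ contains $H^2(-\mathfrak c)$ with the same finite codimension as $W_0$ does. So the proof of Lemma \ref{ind} shows that $\cW$ has index zero. On the open set $\mathscr O$ of parameters for which $\cW$ is regular, define the smooth function
\[
\mathbf p(x,\vartheta,X)=\tfrac32\nabla\chi_1(\cW(x,\vartheta,X)).
\]
For $\ell\in\cL$ we have $\cW(x,\vartheta+\ell,X)=\gamma_\ell\cW(x,\vartheta,X)$, because $\gamma_\ell W_n^\infty=W_n^\infty$. Hence $\mathscr O$ and $\mathbf p$ depend on $\vartheta$ only through its class $[\vartheta]\in\cP/\cL$.

\emph{Step 3: comparison.} Put $X_t=e^{itL}W_0$, where $L=L_{z^2}$. We compare $\gamma_{\ell_t}W(x,t)$ with $\cW(x,\vartheta_t,X_t)$. On $\Sigma_0$ both spaces equal $e^{-i(xz+\vartheta_t)}e^{i\Omega_{\ell_t}}W_0$.

On $\Sigma_n$, $n\ne0$, the first space is given by \eqref{Gn} with $\theta$ replaced by $\theta-(\Omega_{\ell_t}-\ell_t)$. Here $\Omega_{\ell_t}-\ell_t=O((1+t)/n)$. So the only nonzero off-diagonal entry is $O(|\zeta_n^-|e^{-(\nu_n-C_0)t})$, with $C_0$ independent of $N$. We take $N$ so large that $\nu_N\ge C_0+1$. Then the orthogonal projections onto the two spaces differ by $O(e^{-t})$, together with all $x$-derivatives, locally uniformly in $x$.

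Let $\mathscr K\subset(\cP/\cL)\times\Gr$ be the compact set of limit points of $([-tz^2],X_t)$ as $t\to+\infty$. If $([\vartheta],X)\in\mathscr K$, with $\vartheta$ chosen as a limit point of $\vartheta_t$, then $\cW(x,\vartheta,X)$ is a limit of the positive spaces $\gamma_{\ell_t}W(x,t)$. Hence it is positive, and by Lemma \ref{van} it is regular. Thus $\R\times\mathscr K\subset\mathscr O$. By compactness, Step 1 and \eqref{pg},
\begin{equation}\label{model}
p(x,t)=\mathbf p(x,[-tz^2],X_t)+O(e^{-t})\qquad\text{as }t\to+\infty,
\end{equation}
together with all $x$-derivatives.

\emph{Step 4: the limit.} The Pl\"ucker vector of $X_t$ is the orbit of a linear flow. So it is a finite sum $\sum t^je^{\alpha t}\mathbf e_{\alpha,j}$, where $\mathbf e_{\alpha,j}$ lies in the root subspace for the eigenvalue $\alpha$. Among the nonzero terms, let $a$ be the largest value of $\Re\alpha$, and let $j_0$ be the largest $j$ occurring with $\Re\alpha=a$. After division by $t^{j_0}e^{at}$ the sum becomes
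\[
\mathbf e(t)+O(t^{-1}),\qquad\mathbf e(t)=\sum_{\Re\alpha=a}e^{it\Im\alpha}\mathbf e_{\alpha,j_0}.
\]
Root subspaces are independent, so $|\mathbf e(t)|$ is bounded below.

The curve $t\mapsto([-tz^2],\C\mathbf e(t))$ is a smooth image of a dense linear winding of some compact torus. It is recurrent, and it is $O(t^{-1})$-close to $([-tz^2],X_t)$. Hence its closure lies in $\mathscr K$. Therefore
\[
p_\infty(x,t)=\mathbf p(x,[-tz^2],\C\mathbf e(t))
\]
is defined for all real $t$ and is quasi-periodic. By \eqref{model}, $p-p_\infty=O(t^{-1})$ together with all $x$-derivatives.

By recurrence, $p_\infty$ is a limit of time translates of $p$. So it is real, $1$-periodic in $x$, has constant mean, and satisfies $\ddot p_\infty=\frac13\partial^2(\partial^2p_\infty+4p_\infty^2)$. Define $q_\infty$ by $\partial q_\infty=\dot p_\infty$, with the same mean as $q$. Then $(p_\infty,q_\infty)$ is a quasi-periodic solution. The equation gives $\ddot p-\ddot p_\infty=O(t^{-1})$. Interpolation on $[t,t+1]$ gives the same bound for $\dot p-\dot p_\infty$, and hence for $q-q_\infty$. This proves c).

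For negative times the proof is the same, with $\zeta^+$ and $\zeta^-$ interchanged.
\end{proof}

\begin{corollary}\label{qp}
Let $N$ be as in Section 4. Let $\zeta_n^\pm=0$ for $|n|>N$, and let all zeros of $\rho$ in $\Lambda_0$ be simple. Then the solution is global and quasi-periodic.
\end{corollary}

\begin{proof}
Here $\Phi_n=1$. So there is no need to enlarge $N$ in Step 3, and \eqref{model} holds for all real $t$ without a remainder.

Let $f$ be holomorphic on the closure of $\Gamma_0$, and let $M_f(\la)$ be the sum of $f\Pi$ over the points above $\la$. This matrix is single-valued, and it is $O(|\rho|^{-1/2})$ near the zeros of $\rho$. These zeros are simple, so $M_f$ is holomorphic. Since $fg\bpsi=gM_f\bpsi$, we get $fW_0\subset W_0$. Choose $f$ with the same jets as $\Omega_{z^2}$, to a high order, at the points of $\mathfrak c$. It follows that $LW_0\subset W_0$, and so $X_t=W_0$. Thus $p=\mathbf p(x,[-tz^2],W_0)=p_\infty$.
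\end{proof}

\section{Finite-gap approximation}

The solution does not depend continuously on $u$ in any Sobolev norm. The following lemma is the substitute.

\begin{lemma}\label{cont}
Let $u_j,u$ be smooth, let $u_j\to u$ in $\cH^1$, and let $I\ni0$ be a compact interval or a point. Assume that the sequences $\sup_j\sup_{t\in I}|\zeta_n^\pm(u_j)|e^{\pm\nu_nt}$ are rapidly decreasing as $n\to+\infty$. Then the solutions converge in $C^\infty(\T\times I)$.
\end{lemma}

\begin{proof}
One $N$ serves for all $u_j$ and $u$. We identify the spaces $\mH$ by translating the small circles. Each center converges as $j\to\infty$, so the kernels of $C_+-P_+$ converge pointwise and boundedly. Hence the operators $C_+$ converge in norm.

For each $n$ the operators $\cG_n$ converge together with all derivatives in $(x,t)$. By the hypothesis and \eqref{sym}, the rapid decrease in Lemma \ref{ind} is uniform in $j$. Hence $\cG$ and $z(\cG-1)$ converge in norm, together with all derivatives, uniformly on $[0,1]\times I$. The limit operator in \eqref{chi} is invertible on this compact set. The claim follows from \eqref{exp} and \eqref{pq}.
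\end{proof}

Let $\ell^2_1$ be the space of complex sequences $(\zeta_n^\pm)_{n>N}$ with $\sum n^2|\zeta_n^\pm|^2<\infty$.

\begin{lemma}\label{chart}
Let $u\in\cH^1$ and let $N$ be large.

i) The map
\[
\mathcal Z=\big((\wh p_n,\wh q_n)_{0\le n\le N},\ (\zeta_n^\pm)_{n>N}\big)
\]
is a real analytic diffeomorphism of a neighborhood of $u$ in $\cH^1$ onto a ball in $\R^{4N+2}\times\ell^2_1$ centered at $\mathcal Z(u)$. Rapidly decreasing sequences correspond to smooth coefficients.

ii) There is a real analytic function $\delta\not\equiv0$ on this neighborhood such that the zeros of $\rho$ in $\Lambda_0$ are simple wherever $\delta\ne0$.
\end{lemma}

\begin{proof}
Let $\mathscr B\subset\cH^1_\C$ be the ball of radius $\|u\|_1+1$ centered at $0$.

i) Replace $\zeta_n^\pm$ in the definition of $\mathcal Z$ by the leading terms in \eqref{as}. We get a real linear isomorphism whose inverse is bounded uniformly in $N$. The remainder is an analytic map $\mathscr B\to\ell^2_1$ of size $O(N^{-1/2})$, by \eqref{as} with $s=1$. By Cauchy's estimate its derivative at $u$ is $O(N^{-1/2})$ as well. So the inverse function theorem applies.

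Let the coefficients belong to $\cH^s$ and let $\zeta_n^\pm$ be rapidly decreasing as $n\to+\infty$. Since $w^\pm$ are real, \eqref{as} gives $\wh w^\pm_n=O(|n|^{-s-1})$ for both signs of $n$. So the coefficients belong to $\cH^{s+1/4}$. By iteration they are smooth.

ii) For coefficients in $\mathscr B$ the function $\rho$ has no zeros on $\partial\Lambda_0$. Hence the product $\delta$ of the squared differences of its zeros in $\Lambda_0$ is analytic on $\mathscr B$. If $\delta$ vanished on an open subset of $\cH^1$, it would vanish on all of $\mathscr B$. So it suffices to show that $\delta\not\equiv0$ near $0$.

For $p=q=0$ the zeros of $\rho$ are the points $a_n^3$, and they are double \cite{BK1}. For small coefficients they split into pairs $r_n^\pm$, and $\delta$ is $\prod_{|n|\le N}(r_n^+-r_n^-)^2$ times a nonvanishing function. Each factor is analytic, and we check that none vanishes identically.

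For $n=0$ take $q=0$ and a small constant $p\ne0$. Then $r_0^\pm$ are the two distinct critical values of the polynomial $k^3-2pk$.

For $n\ne0$ take the coefficients $\varepsilon v$, where $\wh w_n^+(v)\wh w_{-n}^-(v)\ne0$ and $\varepsilon$ is small. Lemma \ref{red} gives a matrix $B$ of the form \eqref{block} with $2\alpha_0=(1-\omega)(z-a_n)+O(\varepsilon)$ and $b_0,c_0=O(\varepsilon)$. Near $a_n$ the product $|b_0c_0|$ is bounded below by a multiple of $\varepsilon^2$. At a double zero of $\alpha_0^2+b_0c_0$ the vanishing of the derivative would give $\alpha_0=O(\varepsilon^2)$. Then $b_0c_0=O(\varepsilon^4)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
i) We may assume that $0\in I$. We allow $I=\{0\}$, which gives the density of the initial values. Let $u$ be the value at $t=0$, and use the coordinates of Lemma \ref{chart}.

Finitely supported vectors are dense, so there is such a vector $\mathbf v$ for which $\mathcal Z(u)+\mathbf v$ lies in the ball and $\delta\ne0$ at this point. By analyticity, $\delta\ne0$ at $\mathcal Z(u)+\mathbf v/j$ for all large $j$. We modify the latter point in two ways. First, we replace the entries with $n>N_j$ by $0$. Second, we replace the vanishing entries with $N<n\le N_j$ by nonzero numbers of modulus at most $e^{-n^3}$. If $N_j$ is large and these numbers are small, the point moves by less than $1/j$ and $\delta$ remains nonzero.

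Let $u_j$ be the corresponding coefficients. They are smooth, and $u_j\to u$ in $\cH^1$. For $n>N$ outside the support of $\mathbf v$ we have
\[
|\zeta_n^\pm(u_j)|\le|\zeta_n^\pm(u)|+e^{-n^3}.
\]
By Theorem \ref{T2} and Lemma \ref{cont}, the solutions converge in $C^\infty(\T\times I)$.

For $u_j$ the zeros of $\rho$ in $\Lambda_0$ are simple. By \eqref{as} and \eqref{sym}, so are the zeros $r_n^\pm$ with $N<|n|\le N_j$, while $\zeta_n^\pm=0$ for $|n|>N_j$. Outside $\Lambda_0$ there are no zeros other than $r_n^\pm$, since the multipliers are distinct in $U$. Corollary \ref{qp}, with $N_j$ in place of $N$, shows that the solution is global and quasi-periodic.

ii) Given a smooth $u$, define $u_j$ by changing the entries $\zeta_n^\pm$ of $\mathcal Z(u)$ with $n>j$. We replace them by $e^{-t_\pm\nu_n-n}$ if $t_\pm<\infty$, and by $e^{-n^3}$ if $t_\pm=\infty$. By Lemmas \ref{chart} and \ref{cont}, $u_j\to u$ in $C^\infty(\T)$. By \eqref{life}, each $u_j$ has the prescribed lifespan. If $t_+=t_-=\infty$, the solution is global, and by Theorem \ref{T3} it is unbounded in both time directions.
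\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{red}]
The weight $\mathrm w(m)=(1+|m|)^s\min(1+|m|,|z|)$ is increasing in $|m|$ and doubling, uniformly in $|z|\ge1$. Hence $\mathrm w(m+l)\le C_s(\mathrm w(m)+\mathrm w(l))$. Moreover, $\sum\mathrm w(m)^{-2}$ is bounded. Young's inequality gives
\[
\sup|f|\le C_s\|f\|_{s,z},\qquad\|fg\|_{s,z}\le C_s\|f\|_{s,z}\|g\|_{s,z}.
\]
Both $\|p\|_{s,z}$ and $\|q/z\|_{s,z}$ are $O(\|u\|_s)$, so \eqref{Q} gives $\|Q\|_{s,z}=O(\varepsilon)$.

The substitution has the required effect if and only if
\[
\mathcal TV+E=Q+QV-VE,\qquad\text{where}\quad\mathcal TV=\nabla V-ZV+VZ .
\]
The operator $\mathcal T$ multiplies the $m$-th harmonic of the entry $(j,l)$ by $2\pi m-z_j+z_l$. By \eqref{res}, for $j\ne l$ the modulus of this number is $\sqrt3$ times the distance from $z$ to one of the points $a_{\pm m},\omega a_{\pm m},\omega^2a_{\pm m}$. In case (B), the point $a_n$ occurs only for the two off-diagonal harmonics kept by $\cR$, and all other such points are at distance at least $\pi$ from $a_n$. So in both cases $\mathcal T$ has a uniformly bounded inverse on $\ker\cR$.

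We solve the system
\[
V=\mathcal T^{-1}(1-\cR)(Q+QV-VE),\qquad E=\cR(Q+QV-VE).
\]
For small $\varepsilon$ the right side is a contraction of a ball of radius $O(\varepsilon)$. Its fixed point satisfies the stated estimates, and $1+V(x)$ is invertible. The iterations are analytic in $(z,u)$ and converge locally uniformly, so the fixed point is analytic. In case (A) the change $z\mapsto\omega z$ permutes the indices of $Z$ and $Q$ cyclically and preserves $\cR$ and the norm. The last statement of the lemma follows from the uniqueness of the fixed point.
\end{proof}

\end{document}
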